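# Birational structures on compact complex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Kähler surface has an atlas with birational transition maps if and only if it is bimeromorphic to a Hermitian locally symmetric surface. We also prove that every Kato surface is defined by a birational polynomial map of $\mathbb C^2$. Combined with the recently announced global spherical shell theorem, these results prove Dloussky's conjecture that every non-Kähler surface has a birational structure, and determine all compact complex surfaces that have one.

## 1. Introduction

A *birational structure* on a complex surface is a holomorphic atlas with values in $\mathbb P^2$ whose transition maps are locally restrictions of elements of the Cremona group $\mathrm{Cr}=\mathrm{Bir}(\mathbb P^2)$. Smooth projective rational surfaces are covered by Zariski open copies of $\mathbb C^2$, so the charts may take values in any such surfaces. Birational structures pass to blow-ups and to unramified covers.

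In dimension one the analogous notion is a projective structure, and every compact Riemann surface has one. The following was known in dimension two.

* Compact surfaces with affine or projective structures were classified by Inoue–Kobayashi–Ochiai, Kobayashi–Ochiai and Klingler [IKO, KO, Kl].
* Dloussky [D2] conjectured that every compact non-Kähler surface has a birational structure; see also [H, Question 43]. He proved this for Kato surfaces whose curves form a cycle with one branch, and hence for all Kato surfaces with $b_2\le3$. It was also known for Enoki and Inoue–Hirzebruch surfaces, for the surfaces of Hénon maps, and on an open subset of each moduli space with several branches (see [D2]).
* Zhao [Z] classified the birational Kleinian groups on surfaces, apart from certain groups with loxodromic elements. This is the case where the surface is a quotient of a domain, so that the developing map is injective on the holonomy cover.

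We make no assumption on the developing map. Write $\mathbb H$ for the upper half-plane and $\mathbb B^2$ for the ball.

**Theorem A.** *A compact Kähler surface admits a birational structure if and only if it is bimeromorphic to a compact Hermitian locally symmetric surface. Explicitly, this means that it is rational or ruled, or that its minimal model is a free quotient of $\mathbb C^2$, $\mathbb H\times\mathbb C$, $\mathbb H\times\mathbb H$ or $\mathbb B^2$ by holomorphic isometries.*

A *Kato surface* is a minimal compact surface with $b_2>0$ that contains a global spherical shell.

**Theorem B.** *Every Kato surface is defined by a contracting germ which is a birational polynomial map of $\mathbb C^2$. In particular, every Kato surface has a birational structure, and this structure is special in the sense of [D2].*

The global spherical shell (GSS) conjecture says that every minimal class VII surface with $b_2>0$ is a Kato surface. A proof was announced in 2026; see [VII] and the reference [Ope26] there. I have not checked that proof. Theorems A and B do not use it, and it enters only in the last sentence of the following statement.

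**Corollary C.** *Let $X$ be a compact complex surface whose minimal model is not a counterexample to the GSS conjecture. Then $X$ admits a birational structure if and only if it is non-Kähler or bimeromorphic to a Hermitian locally symmetric surface. Given the GSS theorem, this covers all compact complex surfaces, and Dloussky's conjecture holds.*

Section 2 treats non-Kähler surfaces, and Sections 3–7 prove Theorem A. As in [Z], we divide the Kähler case according to the subgroup structure of $\mathrm{Cr}$. Two arguments replace injectivity of the developing map: a Hodge index estimate that excludes loxodromic holonomy (§4), and a contraction procedure that simplifies the developing map (§5).

Standard facts about surfaces are taken from [BHPV].

## 2. Non-Kähler surfaces

We prove a normal form theorem in every dimension $n\ge2$.

**Theorem 2.1.** *Let $P:\mathbb C^n\to\mathbb C^n$ be a birational polynomial map with $P(0)=0$ which maps its critical locus to $0$. Let $s$ be a germ of biholomorphism of $(\mathbb C^n,0)$. Suppose that $F=P\circ s$ is contracting, that is, the eigenvalues of $DF(0)$ have modulus less than $1$. Then $F$ is holomorphically conjugate to $P\circ Q$, where $Q$ is a birational polynomial map with $Q(0)=0$ and $DQ(0)$ invertible.*

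The idea is to approximate $s$ by birational maps, and to absorb the error by a conjugacy together with finitely many birational corrections.

Call a vector field *elementary* if in some linear coordinates it is $z_1^k\partial_2$ or $z_1^{k-1}z_2\partial_2$, with $k\ge1$. If $v$ is elementary and $t$ is small, then $\mathrm{id}+tv$ is a birational polynomial map fixing $0$. The next lemma is a birational version of the Andersén–Lempert argument [AL].

**Lemma 2.2.** *The elementary fields span the polynomial vector fields vanishing at $0$. On every sufficiently small closed ball about $0$, the germ $s$ is a uniform limit of birational polynomial maps fixing $0$.*

*Proof.* By Pieri's rule, the $GL_n$-module of homogeneous vector fields of degree $k$ has two irreducible constituents, one of which is the kernel of the divergence. The span of the elementary fields of degree $k$ is a submodule. It contains a nonzero divergence-free field and a field of nonzero divergence, so it is the whole module.

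For the second assertion we may assume $Ds(0)=I$. The isotopy $s_u(z)=s(uz)/u$, $0\le u\le1$, joins the identity to $s$. It is generated by a time-dependent holomorphic field which vanishes at $0$ and is defined on a fixed ball $B_R$. Trajectories starting in a sufficiently small ball stay in $B_{R/2}$.

Replacing the field by a high Taylor truncation changes the time-one map arbitrarily little. The truncation is a finite sum $\sum_jc_j(u)v_j$ with the $v_j$ elementary. By convergence of Euler's method, its time-one map is the uniform limit, as $M\to\infty$, of the ordered compositions of the maps $\mathrm{id}+M^{-1}c_j(k/M)v_j$, $0\le k<M$. ∎

*Proof of Theorem 2.1.* Choose a Hermitian norm with $\|DF(0)\|<1$. Take $r$ so small that $s$ is an embedding near $\overline B_{2r}$, Lemma 2.2 applies on $\overline B_{2r}$, and $F(\overline B_{r'})\subset B_r$ for some $r'\in(r,2r)$. Let $\mathcal A_k(r)$ be the Banach space of continuous maps $\overline B_r\to\mathbb C^n$ that are holomorphic inside and vanish to order at least $k$ at $0$.

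*Step 1: lifting changes of coordinates through $P$.* Put $J=\det DP$. By the Nullstellensatz there is $\nu\ge2$ such that $J^2$ divides every monomial of degree $\nu-1$ in the components of $P$. So for $\xi\in\mathcal A_\nu(r)$ the map
$$U\xi=\frac{\xi\circ F}{(J\circ s)^2}$$
is holomorphic near $\overline B_{r'}$ and vanishes at $0$. By the closed graph theorem, $U:\mathcal A_\nu(r)\to\mathcal A_1(r')$ is bounded. By Montel's theorem, it is compact as an operator into $\mathcal A_1(r)$.

We now use Tougeron's device. Taylor's formula gives
$$P(z+J(z)w)=P(z)+J(z)DP(z)w+J(z)^2S(z,w),$$
where $S$ is polynomial and $S=O(|w|^2)$. Let $M(z)$ be the adjugate of $DP(z)$. For $z$ near $s(\overline B_r)$ and small $e\in\mathbb C^n$, the equation
$$w+M(z)S(z,w)=M(z)e$$
has a unique small solution $w=W(z,e)$. It is holomorphic, and $W(z,0)=0$. Multiplying the equation by $J\,DP$ gives
$$P\bigl(z+J(z)W(z,e)\bigr)=P(z)+J(z)^2e.$$

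Define $L(\xi)=s+(J\circ s)\,W(s,U\xi)$. This is a holomorphic map from a neighbourhood of $0$ in $\mathcal A_\nu(r)$ to $\mathcal A_1(r)$. It satisfies $L(0)=s$, its derivative $DL(0)$ is compact, and
$$P\circ L(\xi)=(\mathrm{id}+\xi)\circ F.\tag{2.1}$$

*Step 2: solving the conjugacy equation.* Consider
$$T:\mathcal A_\nu(r)\to\mathcal A_1(r),\qquad T\xi=\xi-(Ds)^{-1}DL(0)\xi .$$
It is a compact perturbation of an inclusion of finite codimension, so it is Fredholm. Polynomials are dense in $\mathcal A_1(r)$. Hence some elementary fields $v_1,\dots,v_m$ span a complement of the image of $T$. Put
$$g_t=(\mathrm{id}+t_1v_1)\circ\dots\circ(\mathrm{id}+t_mv_m),$$
$$\Phi(Q_0,t,\xi)=Q_0\circ g_t\circ(\mathrm{id}+\xi)-L(\xi).$$

The map $\Phi$ is defined near $(s,0,0)$ in $\mathcal A_1(2r)\times\mathbb C^m\times\mathcal A_\nu(r)$ and takes values in $\mathcal A_1(r)$. It is holomorphic, because $Q_0$ is evaluated only on $B_{3r/2}$. It vanishes at $(s,0,0)$, where its partial derivative in $(t,\xi)$ is
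$$(t,\xi)\mapsto Ds\cdot\Bigl(\sum t_jv_j+T\xi\Bigr).$$
This operator is surjective and has finite-dimensional kernel. By the implicit function theorem, for every $Q_0$ close to $s$ there is a small $(t,\xi)$ with $\Phi(Q_0,t,\xi)=0$.

Choose $Q_0$ birational and polynomial, by Lemma 2.2. Put $Q=Q_0\circ g_t$ and $h=\mathrm{id}+\xi$. Then $DQ(0)$ is invertible, $Dh(0)=I$, and (2.1) gives $P\circ Q\circ h=h\circ F$. ∎

*Proof of Theorem B.* We recall the construction of Kato surfaces ([D1]; [D2, §3.1]). One takes a sequence $\pi:\hat B\to B$ of point blow-ups over the centre of a ball, and an embedding $\sigma:\overline B\to\hat B$ with $\pi\sigma(0)=0$. One then glues the two boundary collars of $\hat B\setminus\sigma(B)$ by $\sigma\pi$. The germ $\pi\sigma$ is contracting, the ball may be shrunk, and conjugate germs give isomorphic surfaces.

In the standard blow-up chart centred at $\sigma(0)$, the map $\pi$ is a polynomial map $P$ as in Theorem 2.1. So we may replace $\sigma$ by a birational polynomial map $Q$ without changing the surface. Now $\hat B$ is open in a rational surface and the gluing map is birational. This gives the atlas. ∎

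*Proof of Corollary C, given Theorem A.* It suffices to construct birational structures on the minimal non-Kähler surfaces. Those of nonnegative Kodaira dimension have affine structures [IKO]. Class VII surfaces with $b_2=0$ are Inoue or Hopf surfaces [Te], and Inoue surfaces have affine structures [IKO]. Kato surfaces are covered by Theorem B.

A Hopf surface, primary or not, is $(\mathbb C^2\setminus0)/G$, where $G$ contains a central contraction $\gamma$ [Ko]. In Poincaré–Dulac coordinates, $\gamma$ is weighted homogeneous. The eigenvalues of $\gamma^*$ on polynomials of weight $k$ tend to $0$ as $k\to\infty$. So the polynomials are exactly the germs lying in finite-dimensional $\gamma^*$-invariant spaces. Each element of $G$ extends over $0$ and commutes with $\gamma$, so it preserves the polynomials. Thus $G$ consists of polynomial automorphisms. ∎

## 3. The developing map

A *model* is a smooth projective surface with function field $\mathbb C(x,y)$. Identify each point of a model with its local ring in this field, and let $\mathfrak B$ be the union of all models. As a set, this is a version of Manin's bubble space.

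Two models meet in the Zariski open set on which they are isomorphic. So $\mathfrak B$ is a non-Hausdorff complex surface in which every model is open, and $\mathrm{Cr}$ acts on it by biholomorphisms.

For $q\in\mathfrak B$, let $E_q\subset\mathfrak B$ be the exceptional curve of the blow-up of $q$. We say that $q'$ *dominates* $q$ if its local ring does. By the factorization of birational morphisms, there is then a unique chain
$$q=q_0,\ q_1,\dots,\ q_d=q',\qquad q_{i+1}\in E_{q_i}.$$
A point dominates at most one point of a given model.

A birational map that is locally biholomorphic at a point identifies the two local rings, and an element of $\mathrm{Cr}$ is determined by any of its germs. By analytic continuation, a birational structure on $X$ therefore amounts to a homomorphism $\rho:\pi_1(X)\to\mathrm{Cr}$ and a $\rho$-equivariant local biholomorphism
$$\mathrm{dev}:\widetilde X\to\mathfrak B .$$
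We call $\Gamma=\rho(\pi_1X)$ the *holonomy group*. For each model $Y$ we obtain a meromorphic map $D_Y:\widetilde X\dashrightarrow Y$. It is holomorphic at $p$ exactly when $\mathrm{dev}(p)$ dominates a point of $Y$.

**Lemma 3.1.** *If $X$ is compact and $\Gamma$ is trivial, then $X$ is rational.*

*Proof.* The map $\mathrm{dev}$ descends to $X$, and finitely many models $Y_i$ cover its image. Let $Y$ be a model dominating all of them, and let $X'$ be the graph of $D_Y$. Over $X_i=\mathrm{dev}^{-1}(Y_i)$ this graph is $X_i\times_{Y_i}Y$. So $X'\to Y$ is a local biholomorphism of compact connected surfaces. Since $Y$ is simply connected, it is an isomorphism. ∎

## 4. Kähler holonomy has no loxodromic element

The group $\mathrm{Cr}$ acts by isometries on an infinite-dimensional hyperbolic space [Ca]. An element $f$ is *elliptic* if $\deg f^n$ is bounded, and *loxodromic* if $\deg f^n$ grows exponentially.

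The *toric group* is $(\mathbb C^*)^2\rtimes GL_2(\mathbb Z)$. One of its elements is elliptic exactly when its matrix has finite order, and loxodromic exactly when its matrix has spectral radius greater than $1$.

We use the following known results.

**(F1)** [Ca, Ur] A finitely generated subgroup of $\mathrm{Cr}$ with no loxodromic element has a finite-index subgroup which is conjugate into $PGL_3(\mathbb C)$, or preserves a pencil of rational curves, or preserves a pencil of genus one curves.

**(F2)** ([Ur, Theorem 7.1], extending Cantat's theorem in [DP].) If a subgroup of $\mathrm{Cr}$ contains a loxodromic element and an infinite normal subgroup of elliptic elements, then it is conjugate into the toric group.

**(F3)** [DP, Theorem 3] Let $X$ be compact Kähler and let $\rho:\pi_1(X)\to\mathrm{Cr}$ be non-elementary. Then there is a fibration $X\to\Sigma$ onto an orbifold curve such that $\rho$ maps the kernel of $\pi_1(X)\to\pi_1^{\rm orb}(\Sigma)$ to a group of elliptic elements.

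**(F4)** An elementary subgroup containing a loxodromic element has a subgroup of index at most two which maps onto $\mathbb Z$ with kernel consisting of elliptic elements.

To see (F4), note that a subgroup of index at most two fixes an endpoint of the loxodromic axis. Its Busemann character has discrete image, by the gap theorem for dynamical degrees [BC]. The kernel contains no loxodromic element. It contains no parabolic element either: the unique boundary fixed point of a parabolic element is the class of a pencil [Ca], and no loxodromic element preserves a pencil.

**Proposition 4.1.** *The holonomy group of a birational structure on a compact Kähler surface $X$ contains no loxodromic element.*

*Proof.* Suppose that $\Gamma$ contains one. We freely replace $X$ by finite unramified covers. By (F3) and (F4), $\Gamma$ has a normal subgroup $\Gamma_0$ of elliptic elements such that either $\Gamma/\Gamma_0\cong\mathbb Z$, or $\Gamma_0$ contains the holonomy of the general fibre of a fibration $X\to\Sigma$.

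If $\Gamma_0$ is finite, put $\Lambda=\Gamma$. Otherwise we may assume by (F2) that $\Gamma$ is toric, and we let $\Lambda$ be its image in $GL_2(\mathbb Z)$. In both cases $\Gamma_0$ has finite image in $\Lambda$, since torsion subgroups of $GL_2(\mathbb Z)$ are finite. After a further finite cover, one of the following holds:

* **(I)** $\Lambda\cong\mathbb Z$;
* **(II)** the fundamental group of the general fibre of $X\to\Sigma$ has finite image in $\Lambda$.

Let $\hat X\to X$ be the Galois cover with group $\Lambda$.

*Step 1: test forms.* We construct a $\Lambda$-invariant open set $M\subset\hat X$ and nonzero closed semipositive $(1,1)$-forms $R$, compactly supported in $M$, such that
$$\langle\gamma^*S,R\rangle=\langle S,R\rangle\tag{4.1}$$
for every $\gamma\in\Lambda$ and every closed current $S$ of degree two on $M$. It suffices that each $\gamma^*R-R$ have a compactly supported primitive.

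In case (I), take $M=\hat X$. Since $X$ is Kähler, there is a pluriharmonic function $\varphi:\hat X\to\mathbb R$ which the generator of $\Lambda$ increases by $1$. This function is proper. Given a bump function $\beta\ge0$ on $\mathbb R$ with primitive $b$, put
$$R=\beta(\varphi)\,i\partial\varphi\wedge\bar\partial\varphi=d\bigl(i\,b(\varphi)\bar\partial\varphi\bigr).$$
The function $b(\varphi+k)-b(\varphi)$ has compact support, as required.

In case (II), remove from $\Sigma$ any finite set containing the critical values, and let $M$ be the preimage of the rest. The connected components of the lifted fibres are compact. They are the fibres of a proper $\Lambda$-equivariant submersion from $M$ to a connected Riemann surface. Let $R$ be the pull-back of a nonnegative bump $2$-form. On a connected Riemann surface, compactly supported $2$-forms with equal integrals are cohomologous with compact support. This gives (4.1).

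*Step 2: the case $\Lambda=\Gamma$.* The maps $D_Y$ are now defined on $\hat X$. Let $f\in\Gamma$ and put $d_n=\deg f^n=\deg f^{-n}$.

Fix $n$, and choose a model $Y$ on which $\mathrm{id}$, $f^n$ and $f^{-n}$ are all morphisms to $\mathbb P^2$. Let $H,H_+,H_-$ be the corresponding pull-backs of the class of a line. Each has square $1$, and
$$H\cdot H_\pm=d_n,\qquad H_+\cdot H_-=d_{2n}.$$

Define $\theta\in H^2(Y,\mathbb R)$ by $\theta\cdot a=\langle D_Y^*a,R\rangle$. For a curve $C\subset Y$, the number $\theta\cdot C$ is the integral of $R$ over the effective divisor $D_Y^*C$. So $\theta$ is nef. We have $\theta\cdot H>0$, because $D_{\mathbb P^2}$ is generically a local biholomorphism. Equivariance and (4.1) give $\theta\cdot H_\pm=\theta\cdot H$.

Thus $H_++H_--2H$ is orthogonal to a nonzero nef class. By the Hodge index theorem,
$$0\ge(H_++H_--2H)^2=6+2d_{2n}-8d_n.$$
Hence $d_{2^k}\le4^kd_1$ for all $k$. So no $f\in\Gamma$ is loxodromic, a contradiction.

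*Step 3: the toric case.* The pull-backs of $dx/x$ and $dy/y$ descend to $\hat X$, where they span a $\Lambda$-invariant space of closed logarithmic forms. Choose $\tau\in\Lambda$ of spectral radius greater than $1$. This space has a basis $\eta_+,\eta_-$ with
$$\tau^*\eta_\pm=\lambda_\pm\eta_\pm,\qquad|\lambda_\pm|\ne1,\qquad\eta_+\wedge\eta_-\not\equiv0.$$

Let $\eta$ be either form and $\lambda$ its eigenvalue. The closed positive current $S=\sum_C|\mathrm{res}_C\,\eta|\,[C]$ satisfies $\tau^*S=|\lambda|S$. By (4.1), $\langle S,R\rangle=0$ for every test form $R$. Hence the polar curves of $\eta$ lie in level sets of $\varphi$ in case (I), and in fibres in case (II).

In case (II), the union of the poles of $\eta_\pm$ is $\Lambda$-invariant, so it lies over a finite subset of $\Sigma$. Remove this subset when defining $M$. Applying (4.1) to the smooth closed semipositive form $i\eta\wedge\bar\eta$ gives $R\wedge i\eta\wedge\bar\eta=0$. So, on the open set where $R\ne0$, both $\eta_+$ and $\eta_-$ vanish along the fibres. This contradicts $\eta_+\wedge\eta_-\not\equiv0$.

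In case (I), the form $\Theta=\partial\varphi\wedge\eta$ is holomorphic, because $\partial\varphi$ restricts to zero on each polar curve. The current $d\bar\eta$ has type $(1,1)$ by the Poincaré–Lelong formula. Hence the locally integrable form $\Theta\wedge\bar\eta$ is a closed current, and $\tau^*$ multiplies it by $|\lambda|^2$. On the other hand, the compactly supported class of $\beta(\varphi)d\varphi$ is $\tau$-invariant. Therefore
$$0=\int\beta(\varphi)\,d\varphi\wedge\Theta\wedge\bar\eta=\int\beta(\varphi)\,\Theta\wedge\bar\Theta .$$
So $\partial\varphi\wedge\eta_\pm=0$, which gives the same contradiction. ∎

In particular, the virtually cyclic loxodromic groups set aside in [Z, Theorem B] cannot have Kähler quotients.

## 5. Contracting the developing map

In this section and the next, $X$ has a birational structure and satisfies
$$X\text{ is compact Kähler},\qquad\kappa(X)\ge1,\qquad\chi(\mathcal O_X)>0.\tag{$*$}$$
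Condition $(*)$ is preserved by blow-ups, blow-downs and finite unramified covers.

**Lemma 5.1.** *If $C\subset X$ is a smooth genus one curve with $C^2=0$, then $\pi_1(C)$ has finite image in $\pi_1(X)$.*

*Proof.* The curve $C$ is nef and $K_X\cdot C=0$. So $C$ is orthogonal to the pull-back of the canonical class of the minimal model. If $\kappa=2$, this contradicts the Hodge index theorem.

If $\kappa=1$, then $C$ lies in a fibre of the elliptic fibration, and by Zariski's lemma it supports the whole fibre. The fundamental group of a nearby fibre maps onto a finite-index subgroup of $\pi_1(C)$. Its image in $\pi_1(X)$ is trivial because $\chi(\mathcal O_X)>0$ [FM, Chapter II, Theorem 2.3]. ∎

Call a pair $Z_0\subset Z$ of $\Gamma$-invariant subsets of $\mathfrak B$ *admissible* if:

1. $Z$ is open;
2. each point of $\mathfrak B$ dominates at most one point of $Z_0$;
3. no point of $Z$ strictly dominates a point of $Z_0$;
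4. every point of $\mathrm{dev}(\widetilde X)$ lies in $Z$ or dominates a point of $Z_0$.

**Proposition 5.2.** *Let $(Z_0,Z)$ be admissible. Then one of the following holds.*

*(a) The structure descends to a smooth blow-down of $X$, possibly $X$ itself, whose developing map takes values in $Z$.*

*(b) A finite-index subgroup of $\Gamma$ fixes a point of $Z_0$.*

*If $\Gamma$ preserves a pencil with no base point in $Z_0$, then (a) holds.*

*Proof.* We use induction on $b_2(X)$. Give $p\in\widetilde X$ *depth* $0$ if $\mathrm{dev}(p)\in Z$. Otherwise its depth is the length $d$ of the unique chain $q_0,\dots,q_d=\mathrm{dev}(p)$ with $q_0\in Z_0$. Depth is invariant under $\pi_1(X)$.

In the second case, take a model containing $q_0$ and blow up $q_0,\dots,q_{d-1}$. Near $q_d$, the points not lying over $q_0$ belong to $Z$. The others have depth at most $d$, with equality exactly on $E_{q_{d-1}}$. It follows that depth attains a maximum $d$ on $X$. If $d=0$, then (a) holds. If $d>0$, the locus of depth $d$ is a smooth compact curve.

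Let $C$ be a component of this curve, of genus $g$, and let $\widetilde C$ be a component of its preimage in $\widetilde X$. The points $q_0$ and $q=q_{d-1}$ are constant along $\widetilde C$, so the stabilizer $\Pi$ of $\widetilde C$ fixes them.

The map $\mathrm{dev}:\widetilde C\to E_q$ is a local biholomorphism which identifies the normal bundles. The group $\Pi$ acts on $E_q$ and on its normal bundle through $GL(T_q)$. Equivariantly, $K_{E_q}$ is the square of the normal bundle, up to a character. Taking degrees on $C$ gives
$$C^2=g-1.$$

*Suppose $g=0$.* Then $\mathrm{dev}$ maps $\widetilde C$ isomorphically onto $E_q$, so it identifies neighbourhoods of these compact curves. Thus the structure descends to the blow-down of $C$, the new point being sent to $q$. The pair remains admissible, and we apply induction.

*Suppose $g=1$.* Then $\Pi$ is finite by Lemma 5.1. So $\widetilde C$ is a compact genus one curve which is unramified over $\mathbb P^1$. This is impossible.

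*Suppose $g\ge2$.* Then $C^2>0$, so $X$ is projective. By Nori's weak Lefschetz theorem [No], $\Pi$ has finite index in $\pi_1(X)$. This gives (b).

It remains to exclude $g\ge2$ when $\Gamma$ preserves a pencil with no base point in $Z_0$. In that case $\Pi$ preserves the tangent cone of the member through $q$. So a finite-index subgroup of $\Pi$ fixes a point $\infty\in E_q$ and acts affinely on its complement. On the corresponding finite cover $C'$ of $C$, the differential of $\mathrm{dev}$ is a meromorphic section without zeros of $K_{C'}$ twisted by a flat line bundle. Hence $\deg K_{C'}\le0$, a contradiction. ∎

## 6. Holonomy preserving a rational pencil

**Proposition 6.1.** *If $X$ satisfies $(*)$ and $\Gamma$ preserves a pencil of rational curves, then the minimal model of $X$ is covered by $\mathbb H\times\mathbb H$.*

*Proof.* We may assume that the pencil is given by $x$, on which $\Gamma$ acts by Möbius transformations. The indeterminacy set of $x\circ\mathrm{dev}$ is discrete and $\pi_1(X)$-invariant. After finitely many blow-ups of $X$, we may therefore assume that $x\circ\mathrm{dev}:\widetilde X\to\mathbb P^1$ is holomorphic.

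*Step 1: reduction to nodes.* Call $(t,y)$ *adapted* if $t$ is a Möbius function of $x$ and $y$ is any generator of the function field over $\mathbb C(x)$. An adapted pair defines two points of $\mathfrak B$:

* a *regular point*, the origin of the plane with coordinates $(t,y)$;
* a *node*, the origin of the plane with coordinates $(u,w)=(y,t/y)$.

Replacing $t$ by another Möbius function with the same zero changes neither point. Let $Z_0$ be the set of nodes, and $Z$ the set of nodes and regular points. We check that this pair is admissible.

All other points of the two planes above are regular, so $Z$ is open.

At a point strictly dominating a node, the divisor of $t$ is nonreduced. Such a point is therefore not in $Z$.

A point at which $x$ is holomorphic lies on an iterated blow-up of a $\mathbb P^1$-bundle over the $x$-line. The points of the bundle are regular, and blowing up a regular point produces one node and otherwise regular points. This proves condition 4.

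For condition 2, suppose that $q$ dominates the nodes $q_1,q_2$ defined by $(t,y)$ and $(t,y')$. Write $y'=(ay+b)/(cy+d)$ with coefficients in $\mathbb C[t]$. In the local ring of $q_1$, each of $1,y,t,ty,t^2,\dots$ properly divides the next. Hence $y'$ is a unit times $t^ky^e$, with $k\in\mathbb Z$ and $e\in\{0,\pm1\}$.

The orders at $q$ of $y$ and $y'$ both lie strictly between $0$ and the order of $t$. So $(k,e)$ is $(0,1)$ or $(1,-1)$. In both cases $q_1$ dominates $q_2$, and by symmetry $q_1=q_2$.

By Proposition 5.2, we may now assume $\mathrm{dev}(\widetilde X)\subset Z$. The equation $dt=0$ defines a foliation $\mathcal F$ on $X$. It has finitely many singular points, say $\delta$, at each of which $t=uw$. Let $N^*$ be its conormal bundle, locally generated by $dt$, and let $K_{\mathcal F}=T_{\mathcal F}^{-1}$. Then $K_X=K_{\mathcal F}+N^*$.

*Step 2: two index formulas.* We claim that
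$$(N^*)^2=0,\qquad K_{\mathcal F}^2=-\delta.\tag{6.1}$$
The second formula is of the type studied by Deroin and Guillot [DG]. We prove both by Bott's vanishing argument. This step does not use $(*)$.

Suppose that a vector bundle has local frames whose transition matrices are holomorphic functions of $t$ alone. Call a connection *basic* if its matrices in these frames are smooth multiples of $dt$. Basic connections can be patched by partitions of unity. Their curvature is divisible by $dt$, so their characteristic forms of degree four vanish. Applied to $N^*$, this gives $(N^*)^2=0$.

Away from the nodes, two adapted coordinate systems are related by $y'=(ay+b)/(cy+d)$. Normalize the coefficients to be holomorphic in $t$ and not all zero at the point considered. Their determinant is nonzero there, since $y'$ is nonconstant on the leaf. So the frames
$$(\partial_y,\ y\partial_y,\ y^2\partial_y)$$
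define a rank three bundle $V$ off the nodes, with transition matrices depending only on $t$.

Filter each fibre $V_p$ by the order of vanishing at $p$ along the leaf. The graded bundle is
$$\overline V=T_{\mathcal F}\oplus\mathcal O\oplus K_{\mathcal F}.$$
It is defined on all of $X$, and $c_2(\overline V)=-K_{\mathcal F}^2$.

On the local model $(\mathbb C^2,\ t=uw)$, fix a smooth splitting of the filtration off the origin. Fix also a connection on $\overline V$ which, through this splitting, is basic outside the unit ball. After rescaling $u$ and $w$, the nodes of $X$ have disjoint coordinate balls of radius $2$. Use the fixed data on the balls of radius $3/2$, and extend them to a splitting and a basic connection on the rest of $X$.

The second Chern form vanishes outside the unit balls and has the same integral on each of them. So $K_{\mathcal F}^2=-c\,\delta$ for a universal constant $c$. For a ruling of $\mathbb P^1\times\mathbb P^1$ blown up once, $\delta=1$ and $K_{\mathcal F}^2=-1$. Thus $c=1$, which proves (6.1).

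Let $\mathcal I$ be the ideal of the nodes. The sequence $0\to T_{\mathcal F}\to T_X\to N\otimes\mathcal I\to0$ gives $c_2(X)=K_{\mathcal F}\cdot N^*+\delta$. Noether's formula and (6.1) then give
$$K_{\mathcal F}\cdot N^*=4\chi(\mathcal O_X)>0.\tag{6.2}$$
In particular $(K_{\mathcal F}+mN^*)^2>0$ for large $m$, so $X$ is projective.

*Step 3: removing the nodes.* From now on we use only the foliation, its first integral on $\widetilde X$, and (6.1)–(6.2). Since $X$ is not ruled, $K_{\mathcal F}$ is pseudoeffective by Miyaoka's theorem [Br, Chapter 7].

Suppose that an irreducible curve $C$ has $K_{\mathcal F}\cdot C<0$. Then $C^2<0$. A noninvariant curve satisfies $K_{\mathcal F}\cdot C+C^2\ge0$ [Br, Chapter 2], so $C$ is invariant. If it has geometric genus $g$ and $k$ branches through nodes, then $K_{\mathcal F}\cdot C=2g-2+k$. Hence $g=0$ and $k\le1$, and $C$ is smooth. The Camacho–Sad formula gives $C^2=-k$. So $C$ is a $(-1)$-curve containing exactly one node.

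Contract $C$. The first integral $t$ vanishes to order one along $C$, so it descends to a submersion at the new point. Thus $\delta$ drops by one, $N^*$ is the pull-back of the new conormal bundle, and $K_{\mathcal F}^2$ increases by one. Both (6.1) and (6.2) persist.

After finitely many such contractions $K_{\mathcal F}$ is nef, and then (6.1) forces $\delta=0$. So $\mathcal F$ is regular, and
$$K_X^2=2K_X\cdot N^*=8\chi(\mathcal O_X)>0.\tag{6.3}$$
In particular, $X$ is of general type.

*Step 4: uniformization.* We claim that $N^*$ is nef. Otherwise let $N^*\cdot C<0$. For small $\varepsilon>0$, the class $N^*-\varepsilon C$ has positive square and meets the nef class $K_{\mathcal F}$ positively. It is therefore big, and so is $N^*$. This contradicts Bogomolov's theorem that $\Omega^1_X$ has no big invertible subsheaf.

Suppose that $C$ is a smooth rational curve with $C^2<0$. By the Camacho–Sad formula it is not invariant. So the map $N^*|_C\to K_C$ is nonzero, which gives $N^*\cdot C\le-2$, a contradiction. There is thus no such curve, and $K_X$ is ample.

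By the Aubin–Yau theorem, $X$ has a Kähler–Einstein metric. By (6.3), the subbundle $N^*\subset\Omega^1_X$ has the same slope as $\Omega^1_X$. It is therefore parallel, by the equality case of the Kobayashi–Lübke slope inequality. By de Rham's theorem, $\widetilde X$ is a product of two complete curves of constant negative curvature. ∎

## 7. Proof of Theorem A

**Existence.** The holomorphic isometries of $\mathbb C^2$, $\mathbb H\times\mathbb C$, $\mathbb H\times\mathbb H$ and $\mathbb B^2$ are birational in the standard coordinates. So their free quotients, and all blow-ups of these, have birational structures. Rational surfaces have tautological ones.

An irrational ruled surface $X\to C$ is obtained from $C\times\mathbb P^1$ by blow-ups and blow-downs in fibres. Cover $C$ by discs $\Delta\subset\mathbb P^1$ from a projective atlas. Perform on $\mathbb P^1\times\mathbb P^1$ the operations that take place over $\Delta$. This embeds $X|_\Delta$ in a rational surface, and the resulting transition maps are birational.

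**Necessity.** Let $X$ be a compact Kähler surface with a birational structure. If $\kappa(X)=-\infty$, then $X$ is rational or ruled. So assume $\kappa(X)\ge0$, which implies $\chi(\mathcal O_X)\ge0$.

Suppose $\chi(\mathcal O_X)=0$. Then the minimal model is a torus, a hyperelliptic surface, or a properly elliptic surface with $c_2=0$. The first two are flat. The last is a free isometric quotient of $\mathbb H\times\mathbb C$, since $b_1$ is even [W, Theorem 7.4].

Suppose $\chi(\mathcal O_X)>0$ and $\kappa(X)=0$. Then a finite cover of $X$ is a blown-up K3 surface. This cover is simply connected and not rational, contrary to Lemma 3.1.

It remains to consider surfaces satisfying $(*)$. We show that the minimal model is covered by $\mathbb H\times\mathbb H$ or $\mathbb B^2$. This conclusion is unaffected by finite unramified covers, blow-ups and blow-downs. By Proposition 4.1 and (F1), there are three cases.

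*Case 1: $\Gamma$ preserves a rational pencil.* This is Proposition 6.1.

*Case 2: $\Gamma$ preserves a genus one pencil.* Then $\Gamma$ acts by automorphisms on the relatively minimal rational elliptic surface $Y$ of the pencil. The indeterminacy set of $D_Y$ is therefore $\pi_1(X)$-invariant, and we may blow up $X$ to make $D_Y$ holomorphic. The pair $Z_0=Z=Y$ is then admissible. By Proposition 5.2, we may assume that $\mathrm{dev}$ is a local biholomorphism $\widetilde X\to Y$.

After a finite cover, $\Gamma$ preserves one of the singular fibres. By the canonical bundle formula, this fibre is the divisor of a section of $-mK_Y$ for some $m>0$, and $\Gamma$ preserves that section up to scalars. Its pull-back is a nonzero section of $-mK_X$ twisted by a flat line bundle. Hence $K_X\cdot\omega\le0$ for a Kähler class $\omega$. This contradicts $\kappa(X)\ge1$.

*Case 3: $\Gamma\subset PGL_3(\mathbb C)$.* Blow up $X$ to make $D_{\mathbb P^2}$ holomorphic, and apply Proposition 5.2 with $Z_0=Z=\mathbb P^2$.

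In alternative (b), a finite-index subgroup preserves the pencil of lines through a point, and Case 1 applies.

In alternative (a), a blow-down of $X$ has a flat projective structure. It therefore satisfies $c_1^2=3c_2$ [KO], that is, $c_1^2=9\chi(\mathcal O)>0$. So it is of general type. By the Bogomolov–Miyaoka–Yau inequality it is minimal, and by the equality case it is a quotient of $\mathbb B^2$. ∎
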